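\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{Pf}{\medskip\noindent{\bf Proof: }}{$\diamondsuit$\medskip}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\GG}{\mathcal{G}}

\begin{document}
\title{Invariant measures and invariant Cartan geometries\\ for actions of Kazhdan Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Actions of large Lie groups on closed manifolds are expected to have an algebraic origin. When a geometric structure is preserved, this expectation is supported by Gromov's theory and by the embedding theorems of Zimmer and of Bader, Frances and Melnick \cite{BFM}. For example, by \cite[Theorem 1.7]{BFM}, a semisimple group without compact factors that preserves a Cartan geometry and a finite volume is transitive as soon as it has an open orbit. A more basic question, going back to Zimmer \cite{Z86} (see also \cite{Lab}), is whether the geometry has to be assumed at all. The examples of Katok and Lewis \cite{KL} show that one can hope to find it only on an open subset.

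Smooth classification theorems without an invariant geometry are known under partial hyperbolicity and accessibility \cite{DSVX}, for real-analytic lattice actions with an ergodic volume \cite{RW}, and for locally free actions whose orbits have codimension one \cite{AS}. All of these concern groups of higher rank.

This paper treats $C^\infty$ actions, in every dimension, of all simple Lie groups with property (T), including those of rank one. We show that a single invariant measure with no Lyapunov exponents transverse to the orbits produces an invariant Cartan geometry on an open set, and that the measure is smooth and homogeneous (theorem \ref{main}). No invariant volume is assumed. We deduce a classification of all invariant measures in low dimension (corollary \ref{low}), an entropy rigidity theorem (corollary \ref{entropy}) and a global stability theorem (theorem \ref{global}). Measures with nonzero transverse exponents are outside the scope of the method, so the general classification problem is not settled here.

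\subsection{Statement and discussion of main theorem}

\textbf{Conventions and notations.} Manifolds and actions are $C^\infty$. Unless otherwise stated:
\begin{itemize}
\item $G$ is a connected, noncompact, linear simple Lie group with property (T). Thus $G$ has real rank at least two, or is locally isomorphic to $\mathrm{Sp}(n,1)$ with $n\ge2$, or to $F_4^{-20}$. Passing to a finite cover, we take $G$ algebraically simply connected.
\item $M$ is a closed connected manifold on which $G$ acts nontrivially.
\item $\Omega\subset M$ is the open set where the action is locally free, and $Q\to\Omega$ is the normal bundle of the orbits. Its rank is $d=\dim M-\dim G$.
\end{itemize}

An ergodic invariant probability measure that is not a point mass is carried by $\Omega$. Its \emph{transverse exponents} are the Lyapunov exponents of the elements of $G$ on $Q$.

\begin{definition}
A \emph{standard $G$-space} is a manifold $K\backslash(G\times G')/\Lambda$ on which $G$ acts by left translations. Here $G'$ is a Lie group with finitely many components, $\Lambda<G\times G'$ is a lattice with dense projection to $G'$, and $K<G'$ is a compact subgroup acting freely.
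\end{definition}

A standard space has a unique invariant probability measure, the image of Haar measure. Examples are $G/\Gamma$, suspensions of transitive-closure isometric actions of lattices, and quotients by irreducible lattices in products. The lattice $\Lambda$ is not required to be cocompact.

\begin{theorem}\label{main}
There is an invariant open set $U\subset\Omega$ with the following properties.
\begin{enumerate}
\item On $U$, the group $G$ preserves a smooth pseudo-Riemannian metric. It is locally the product of the Killing metric along the orbits and a Riemannian metric.
\item The closure in $U$ of every orbit is a submanifold, equivariantly diffeomorphic to a standard $G$-space.
\item Every ergodic invariant probability measure with vanishing transverse exponents is carried by $U$, and is the Haar measure of one of these submanifolds.
\end{enumerate}
\end{theorem}

Parts (2) and (3) are analogues of Ratner's orbit closure and measure classification theorems, on a manifold with no homogeneous structure given in advance. The measure in (3) could a priori live on a Cantor set of orbits. The theorem says that it is smooth on a submanifold, and that a whole neighborhood of this submanifold is filled by algebraic actions.

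The closest earlier result about such actions is Zimmer's arithmeticity theorem \cite{Z88}. It concerns foliations of closed manifolds by higher rank symmetric spaces that are \emph{assumed} to be Riemannian. Here the transverse metric is a conclusion.

\subsection{Transverse structures and low dimensions}

The first consequence has the form of an embedding theorem: either $\lieg$ embeds in the transverse structure group, or the action is algebraic.

\begin{corollary}\label{embed}
Let $\mu$ be an ergodic invariant probability measure, not a point mass. Suppose that $G$ preserves a $\mu$-measurable reduction of $Q$ to an algebraic group $R<\mathrm{GL}_d(\RR)$. Then either $\lieg$ embeds in $\mathfrak r$, or $\mu$ is the Haar measure of a standard submanifold of $U$.
\end{corollary}

Let $n(G)$ be the least dimension of a nontrivial real representation of $\lieg$. The next statement is a counterpart, for connected groups, of Zimmer's conjecture on lattice actions in low dimension.

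\begin{corollary}\label{low}
Suppose $\dim M<\dim G+n(G)$. Then every ergodic invariant probability measure is a point mass or the Haar measure of a standard submanifold. If $G$ preserves a volume, then $U$ is dense and has full volume.
\end{corollary}

For $\mathrm{SL}_n(\RR)$ this covers orbits of codimension up to $n-1$, and for $\mathrm{Sp}(n,1)$ codimension up to $4n+3$.

\subsection{Entropy rigidity}

For $a\in G$, let $h_0(a)=\sum\log^+|z|$, the sum being over the eigenvalues $z$ of $\Ad a$. This is the entropy of $a$ on $G/\Gamma$.

\begin{corollary}\label{entropy}
Let $\mu$ be an absolutely continuous invariant probability measure, and let $h_0(a)>0$. Then $h_\mu(a)\ge h_0(a)$, with equality if and only if $\mu(U)=1$. If equality holds and $\mu$ is ergodic, then an invariant open set of full measure is equivariantly diffeomorphic to a standard $G$-space.
\end{corollary}

\subsection{A global result}

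\begin{theorem}\label{global}
Suppose the action is locally free. If some orbit has compact closure in $U$, then $U=M$.
\end{theorem}

For instance, suppose a locally free action of codimension less than $n(G)$ has one compact orbit. Then it is isometric for a pseudo-Riemannian metric on all of $M$, and all its orbit closures are standard.

\subsection{A regularity theorem for Kazhdan groups}

Everything rests on the following statement, in which neither simplicity nor compactness plays a role.

\begin{theorem}\label{reg}
Let $G$ be any Lie group with property (T), acting locally freely on a manifold $\Omega$, and let $Q$ be the normal bundle of the orbits. There is an invariant open set $U\subset\Omega$ such that:
\begin{enumerate}
\item $Q|_U$ has a smooth invariant Euclidean metric;
\item if $U\neq\emptyset$, it carries an invariant probability measure equivalent to Lebesgue measure;
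\item every invariant probability measure for which $Q$ has a measurable invariant metric is carried by $U$.
\end{enumerate}
\end{theorem}

For discrete groups, measurable invariant metrics were studied by Zimmer \cite{Z91}, and his conjectures on discrete Kazhdan groups are the subject of the recent preprint \cite{T}. No novelty is claimed for the discrete case.

The idea of interpolating between exponential convergence in $L^2$ and slow growth of derivatives comes from Fisher and Margulis \cite{FM05}, and from Brown, Fisher and Hurtado \cite{BFH}. Those papers control derivatives at every point, and no such control is available here. We instead run a random walk on the bundle of transverse metrics and kill it outside a compact set. The survival probabilities $u_k$ have polynomially bounded derivatives. Property (T) makes $u_{k+2}u_k-u_{k+1}^2$ exponentially small in $L^1$, and therefore at \emph{every} point. This turns the measurable condition ``$u_k$ decays slowly'' into an open one.

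\section{Background on measure theory}

\subsection{Spectral gap}

Here $G$ is any Lie group with property (T). It is compactly generated and unimodular. Let $p_0$ be a smooth, compactly supported, symmetric probability density, positive on a large generating neighborhood of the identity. Put $p=p_0*p_0$ and $S=\supp p$, and let
$$Pf(y)=\int f(gy)\,p(g)\,dg.$$
By property (T), there is $\lambda=e^{-\beta}<1$ such that in every unitary representation, $0\le P\le\lambda$ on the orthogonal complement of the invariant vectors \cite{BHV}.

\begin{lemma}\label{tail}
Let $\nu$ be an ergodic invariant probability measure on a $G$-space $Y$. Then $\nu(Y\setminus S^nA)\le\lambda^{2n}/\nu(A)^2$. In particular, if $|\phi(gy)-\phi(y)|\le D$ for all $g\in S$, then $e^{s\phi}\in L^1(\nu)$ for some $s>0$ depending only on $D$.
\end{lemma}

\begin{Pf}
The function $P^n1_A$ vanishes outside $S^nA$, and $\|P^n1_A-\nu(A)\|_2\le\lambda^n$. For the second statement, take for $A$ a sublevel set of $\phi$.
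\end{Pf}

\begin{lemma}\label{spec}
Let $m$ be an ergodic $\sigma$-finite invariant measure, and let $\chi\in L^2(m)$ with $0\le\chi\le1$. Put $\KK=\chi P\chi$, and let $\Pi$ be its spectral projection for $(\lambda,1]$. Then $\Pi$ has rank at most one, and $\Pi=0$ if $m$ is infinite. If $\theta$ denotes the eigenvalue, then
\begin{equation}\label{dec}
\KK^kf=\theta^k\,\Pi f+r_k,\qquad\|r_k\|_2\le\lambda^k\|f\|_2 .
\end{equation}
Suppose $m=\nu$ is a probability measure, and put $\psi=\Pi\chi$.
\begin{enumerate}
\item If $\Pi\ne0$, then $\nu(\chi\ne0)\ge\|\psi\|_2^2\ge(\theta-\lambda)/(1-\lambda)$, and $\Pi f=\psi\int f\psi\big/\int\psi^2$.
\item If $\theta\ge1-\epsilon$, then $\|\psi-1\|_2^2\le c\,\epsilon$, where $c$ depends only on $\lambda$.
\item If $\nu(\chi\ne1)\le\epsilon<(1-\lambda)/2$, then $\Pi\neq0$ and $\theta\ge1-2\epsilon$.
\end{enumerate}
\end{lemma}

\begin{Pf}
If $m$ is infinite there are no invariant vectors, so $\KK\le\lambda$. Otherwise
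$$\langle\KK f,f\rangle\le\lambda\|f\|^2+(1-\lambda)\langle f,\chi\rangle^2 ,$$
so $\KK\le\lambda$ on a hyperplane, and (\ref{dec}) follows. Applying the inequality to a unit eigenvector gives (1).

For (2), note that $1\ge\|\chi\|^2\ge\|\psi\|^2\ge1-\epsilon/(1-\lambda)$. Moreover $\|\chi-\psi\|^2=\|\chi\|^2-\|\psi\|^2$ and $\|1-\chi\|^2\le1-\|\chi\|^2$. For (3), use $\langle\KK1,1\rangle=\langle P\chi,\chi\rangle\ge(\int\chi)^2$.
\end{Pf}

\subsection{Superrigidity}

Now $G$ is simple, as in the conventions. We use the following form of the Borel density theorem \cite[Corollary 3.2]{BFM}. If $G$ acts algebraically on a variety, then an equivariant measurable map from a probability-preserving $G$-space to this variety takes almost all its values in the fixed set. Applied to stabilizer subalgebras, this shows that an ergodic measure is a point mass or is carried by $\Omega$.

We also use cocycle superrigidity. It is due to Zimmer in higher rank and to Corlette and Zimmer in rank one; the version below is from \cite{FM03} and \cite{FH}.

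\begin{theorem}\label{sr}
Consider a measurable cocycle over an ergodic probability-preserving action of $G$, with values in $\mathrm{GL}_n(\RR)$, which is bounded on compact subsets of $G$. It is cohomologous to $\rho(g)c(g,x)$, where $\rho$ is a representation of $G$ and $c$ takes values in a compact group centralizing $\rho(G)$.
\end{theorem}

This applies to $TM$. It also applies to $Q$, with the quotient of a Riemannian metric on $M$.

\begin{lemma}\label{meas}
Let $\nu$ be an ergodic invariant probability measure on $\Omega$, and let $h_0(a)>0$. Then $a$ has no positive exponent on $Q$ if and only if $Q$ has a measurable invariant metric. In that case all transverse exponents vanish, and the tangent bundle of the orbits has a measurable invariant complement $E$. This complement is the intersection of the neutral Oseledets spaces of a fixed countable set of conjugates of $a$.
\end{lemma}

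\begin{Pf}
In every nontrivial irreducible representation of $G$, the element $a$ has an eigenvalue of modulus greater than $1$. Theorem \ref{sr} for $Q$ therefore gives the first implication. The converse, and the vanishing of all exponents, follow from Poincar\'e recurrence.

Apply theorem \ref{sr} to $TM$, and write the space of $\rho$ as $V^G\oplus V'$ with $V'$ invariant. The unstable spaces of a countable dense set of conjugates of $a$ span $V'$. They are tangent to the orbits, since there are no transverse exponents. They also span the tangent space of the orbits, where the cocycle is $\Ad$. Hence $V'$ is that tangent space, and we take $E=V^G$.
\end{Pf}

\section{The killed random walk on transverse metrics}

In this section and the next, $G$ and $\Omega$ are as in theorem \ref{reg}.

Let $\pr:\QQ\to\Omega$ be the bundle of Euclidean metrics on $Q$. Its fibers are copies of the symmetric space $\mathrm{GL}_d(\RR)/\mathrm O(d)$, and $G$ permutes them isometrically. Choose a splitting
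$$T\QQ=\mathcal O\oplus\mathcal H\oplus\mathcal V,$$
where $\mathcal O$ is tangent to the orbits and $\mathcal V$ is vertical. At a point $q$, the space $\mathcal H_q\cong Q_{\pr q}$ is normed by $q$ itself. Thus $G$ acts isometrically on $\mathcal V$, and isometrically on $\mathcal H$ modulo $\mathcal O\oplus\mathcal V$.

Together with Haar measure along $\mathcal O$, these metrics define a smooth invariant measure $m$ on $\QQ$. No invariant measure on $\Omega$ is needed for this. When the ergodic component of $m$ through $q$ is finite, we normalize it to a probability measure $\nu_q$, and write $\EE f(q)=\int f\,d\nu_q$.

A \emph{cutoff} is a function $\chi\in C_c^\infty(\QQ)$ with $0\le\chi\le1$. Given a cutoff, we put
$$\KK=\chi P\chi,\qquad u_k=\KK^k\chi .$$
The $u_k$ are smooth and supported in $\supp\chi$. They decrease with $k$ and increase with $\chi$. Constants below may depend on $\chi$.

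\subsection{Two uniform estimates}

\begin{lemma}\label{poly}
For each $j$ there is $N$ such that $\|\KK^kf\|_{C^j}=O(k^N)$ for all $f\in C^j$.
\end{lemma}

\begin{Pf}
We use induction on $j$, the case $j=0$ being clear. Fix a connection $\nabla$ on $\QQ$. For bounded vectors $v_1,\dots,v_j$ at $q$,
\begin{equation}\label{top}
\nabla^j(\KK u)(v_1,\dots,v_j)=\chi(q)\!\int\!\chi(gq)\,\nabla^ju(gv_1,\dots,gv_j)\,p(g)\,dg+O(\|u\|_{C^{j-1}}).
\end{equation}
For $Y\in\lieg$, we have $Pu(e^{tY}q)=\int u(gq)\,p(ge^{-tY})\,dg$. So a derivative along the orbit falls on $p$. Consequently, if one of the $v_i$ lies in $\mathcal O$, the left side of (\ref{top}) is $O(\|u\|_{C^{j-1}})$.

Let $a_i(k)$ be the supremum of $|\nabla^j\KK^kf|$ on $j$-tuples of unit vectors, of which $i$ lie in $\mathcal H$ and the others in $\mathcal V$. An element $g\in S$ takes a unit vector of $\mathcal V$ to a unit vector of $\mathcal V$. It takes a unit vector of $\mathcal H$ to a unit vector of $\mathcal H$, plus a vector of $\mathcal O\oplus\mathcal V$ that is bounded over $\supp\chi$.

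Expand (\ref{top}) with $u=\KK^{k-1}f$. By the previous paragraph and the induction hypothesis, the terms with an argument in $\mathcal O$ grow polynomially in $k$. So for some $N'$,
$$a_i(k)\le a_i(k-1)+C\sum_{i'<i}a_{i'}(k-1)+Ck^{N'}.$$
Induction on $i$ finishes the proof.
\end{Pf}

For an integer $j\ge0$, put $j^*=3(j+\dim\QQ)$.

\begin{lemma}\label{wron}
Let $f\in C_c^{j^*}(\QQ)$, and put $w_k=u_k\,\KK^{k+1}f-u_{k+1}\,\KK^kf$. Then $\|w_k\|_{C^j}=O(e^{-\beta k/2})$.
\end{lemma}

\begin{Pf}
Apply (\ref{dec}) on each ergodic component of $m$. The two main terms both equal $\theta^{2k+1}\,\Pi f\,\Pi\chi$, so they cancel. Integrating over the components gives $\|w_k\|_{L^1(m)}=O(\lambda^k)$.

The $w_k$ are supported in a fixed compact set, so the Gagliardo--Nirenberg inequality gives
$$\|w_k\|_{C^j}\le C\,\|w_k\|_{L^1}^{2/3}\,\|w_k\|_{C^{j^*}}^{1/3}.$$
The last factor grows polynomially by lemma \ref{poly}.
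\end{Pf}

\subsection{Slow decay is an open condition}

Put $\delta=\beta/20$, and define
$$O_\chi=\Big\{q\in\QQ\ :\ \limsup_{k\to\infty}\tfrac1k\log u_k(q)>-\delta\Big\}.$$

\begin{proposition}\label{open}
The set $O_\chi$ is open.
\begin{enumerate}
\item On $O_\chi$, the limits $\theta=\lim u_{k+1}/u_k$ and $\psi=\lim u_k/\theta^k$ exist locally uniformly, and are positive. Almost every $q\in O_\chi$ has a finite ergodic component, and $\theta$, $\psi$ agree almost everywhere on $O_\chi$ with the quantities of lemma \ref{spec}.
\item For each $j$ there is $\epsilon_j>0$ with the following property. On $\{\theta>1-\epsilon_j\}$, the function $\psi$ is $C^j$. For $f\in C_c^{j^*}(\QQ)$, the limit $Rf=\lim\KK^kf/u_k$ exists there and is $C^j$. Almost everywhere on this set,
\begin{equation}\label{R}
Rf(q)=\int f\psi\,d\nu_q\Big/\int\psi^2\,d\nu_q .
\end{equation}
\end{enumerate}
\end{proposition}

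\begin{Pf}
Put $\theta_i=u_{i+1}/u_i$. Lemma \ref{wron}, with $f=\KK\chi$, gives at every point
$$|u_{i+2}u_i-u_{i+1}^2|\le Ce^{-\beta i/2}.$$
Suppose that at a point $q$, for some $k$,
\begin{equation}\label{start}
u_k\ge e^{-\delta k}\qquad\text{and}\qquad\theta_k\ge e^{-\delta}.
\end{equation}
As long as $\theta_k,\dots,\theta_i\ge e^{-2\delta}$, we have $u_l\ge e^{-2\delta l}$ for $k\le l\le i+1$. Therefore
\begin{equation}\label{cauchy}
|\theta_{i+1}-\theta_i|=\frac{|u_{i+2}u_i-u_{i+1}^2|}{u_iu_{i+1}}\le C'e^{-\beta i/4}.
\end{equation}
If $k$ exceeds a constant $k_0(\chi)$, these increments add up to less than $e^{-\delta}-e^{-2\delta}$. By induction, (\ref{cauchy}) then holds for all $i\ge k$. Hence $\theta_i$ and $u_i/\theta^i$ converge to positive limits, uniformly on the set defined by (\ref{start}).

Now let $q\in O_\chi$. The sequence $e^{\delta k}u_k(q)$ is unbounded, while $u_k(q)$ decreases. So (\ref{start}) holds at $q$ with strict inequalities, for some $k\ge k_0$. It then holds near $q$, and $\theta$ is continuous there. As $\log\theta=\lim\frac1k\log u_k$, the set $O_\chi$ is open.

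By Borel--Cantelli, the remainder in (\ref{dec}) is $O(\lambda^{k/2})$ almost everywhere. This identifies $\theta$ and $\psi$, shows that the components are finite, and gives (\ref{R}).

For (2), observe that
$$\frac{\KK^{k+1}f}{u_{k+1}}-\frac{\KK^kf}{u_k}=\frac{w_k}{u_ku_{k+1}}.$$
By lemmas \ref{poly} and \ref{wron}, on compact subsets of $\{\theta>1-\epsilon_j\}$ the $C^j$ norm of this function is
$$O\big(e^{-\beta k/2}\,k^N(1-\epsilon_j)^{-(2j+2)k}\big).$$
This is $O(e^{-\beta k/4})$ if $\epsilon_j$ is small, so $Rf$ is $C^j$. In particular $\theta=R(\KK\chi)$ is $C^j$, and $\|\theta_k-\theta\|_{C^j}=O(e^{-\beta k/4})$. Finally,
$$u_{k+1}\theta^{-k-1}-u_k\theta^{-k}=u_k\theta^{-k-1}(\theta_k-\theta)$$
is summable in $C^j$, so $\psi$ is $C^j$.
\end{Pf}

Let $O$ be the union of the sets $O_\chi$ over all cutoffs.

\begin{lemma}\label{exh}
\begin{enumerate}
\item Given $\chi$ and a small $\epsilon>0$, there is a compact set $C\subset O_\chi$ such that $\nu(C)\ge1-O(\epsilon)$ for every ergodic invariant probability measure $\nu$ on $\QQ$ whose eigenvalue is at least $1-\epsilon$. The implied constant depends only on $\lambda$.
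\item Given $\chi$ and $\epsilon>0$, there is a cutoff $\chi'\ge\chi$ whose function $\theta'$ exceeds $1-\epsilon$ everywhere on $O_\chi$.
\item The open set $O$ is invariant, and is a union of fibers of $\pr$. It carries every invariant probability measure on $\QQ$.
\end{enumerate}
\end{lemma}

\begin{Pf}
(1) For large $k$, the compact set
$$C=\{u_k\ge e^{-\delta k/2},\ u_{k+1}\ge e^{-\delta/2}u_k\}$$
lies in $O_\chi$, by (\ref{cauchy}). By lemma \ref{spec} and Chebyshev's inequality, outside a set of $\nu$-measure $O(\epsilon+\lambda^k)$ we have $\psi\ge1/2$ and $|r_k|,|r_{k+1}|\le\lambda^{k/2}$. For large $k$, independent of $\nu$, these inequalities and (\ref{dec}) put the point in $C$.

(2) By lemma \ref{spec}(1), the numbers $\nu_q(\supp\chi)$ are bounded below for almost all $q\in O_\chi$. Take $\chi'=1$ on $S^n\supp\chi$, with $n$ large. Lemmas \ref{tail} and \ref{spec}(3) give $\theta'\ge1-\epsilon/2$ almost everywhere on $O_\chi$. Since $O_\chi\subset O_{\chi'}$ and $\theta'$ is continuous, this holds everywhere on $O_\chi$.

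(3) Let $q\in O_\chi$, and let $N$ be a compact neighborhood of $q$ in $O_\chi$. Given $g$, choose $n$ with $p^{*n}(g^{-1})>0$, and choose $\chi'\ge\chi$ equal to $1$ on $S^ngq$. Then $u'_{k+n}(gq)\ge c\inf_Nu_k$ for some $c>0$. So $gq\in O$ if $N$ is small.

If $q'$ is in the fiber of $q$, then $gq'$ stays at a fixed distance from $gq$. So $u'_k(q')\ge u_k(q)$ for a large enough cutoff $\chi'$, and $q'\in O$.

Finally, by (1) and lemma \ref{spec}(3), every ergodic invariant probability measure gives positive mass to $O$, hence full mass.
\end{Pf}

Parts (1) and (2) together give the following property.
\begin{itemize}
\item[$(*)$] For every compact $A\subset O$ and every $\epsilon>0$, there is a compact $C\subset O$ such that $\nu_q(C)>1-\epsilon$ for almost all $q\in A$.
\end{itemize}

\section{Proof of theorem \ref{reg}}

Put $U=\pr(O)$, so that $O=\pr^{-1}(U)$. A measurable invariant metric lifts an invariant probability measure from $\Omega$ to $\QQ$. So part (3) follows from lemma \ref{exh}(3).

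Almost all components of $m|_O$ are finite. Hence $m|_O$ is equivalent to an invariant probability measure, whose projection to $U$ gives part (2). We denote the ergodic components of this projection by $\nu_x$, for $x\in U$. It remains to construct the metric.

\subsection{Smooth invariant functions}

By $(*)$, we can cover $O$ by countably many relatively compact open sets $N_l$, and choose nonnegative $f_l\in C_c^\infty(O)$ with $\EE f_l\ge1/2$ almost everywhere on $N_l$.

\begin{lemma}\label{ratio}
For $f\in C_c^\infty(O)$, the ratio $\EE f/\EE f_l$ agrees almost everywhere on $N_l$ with a smooth function.
\end{lemma}

\begin{Pf}
Fix $j$. By lemma \ref{exh}(2), there is a cutoff with $\theta>1-\min(\epsilon_j,\epsilon_{j^*})$ on $\overline N_l\cup\supp f\cup\supp f_l$. Then $f/\psi$ and $f_l/\psi$ are $C^{j^*}$. So $R(f/\psi)$ and $R(f_l/\psi)$ are $C^j$ on $N_l$.

By (\ref{R}), the second of these functions is at least $1/2$, and their quotient is $\EE f/\EE f_l$. This quotient does not depend on the cutoff, so it is $C^j$ for every $j$.
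\end{Pf}

Choose $c_i>0$ decreasing so fast that $f_0=\sum_{i\ge1}c_if_i$ is bounded, and that $\sum_ic_i\,\EE f_i/\EE f_l$ converges in $C^\infty(N_l)$ for every $l$. Then the functions
$$F_i=\EE f_i/\EE f_0$$
are smooth on all of $O$. They are invariant and nonnegative, and $F_i>0$ on $N_i$.

\subsection{The metric}

We claim that the support of $F_i$ is proper over $U$. Fix $q_0\in O$. By $(*)$, there is a compact set $C$ which has measure greater than $3/4$ for almost every component that charges $\supp f_i$ or a given compact neighborhood of $q_0$.

Let $q$ and $q'$ be typical points of one fiber, with $F_i(q)\ne0$ and $q'$ close to $q_0$. For large $k$, both $P^k1_C(q)$ and $P^k1_C(q')$ exceed $1/2$. So some $g$ takes both points into $C$. The distance from $q$ to $q'$ is therefore bounded by the diameters of the fibers of $C$. This proves the claim.

We can now integrate over the fibers, with respect to their invariant measures:
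$$\sigma_i(x)=\int_{\QQ_x}F_i(q)\,q\,dq .$$
This is a smooth, invariant, positive semidefinite form on $Q|_U$. It is definite over $\pr(N_i)$. A rapidly convergent positive combination $\sigma$ of the $\sigma_i$ is the required metric. $\diamondsuit$

\subsection{Exceptional orbits}

The next lemma will let us pass from almost every point of $U$ to every point.

\begin{lemma}\label{every}
Each $x_0\in U$ has a neighborhood $N$ with the following properties.
\begin{enumerate}
\item There is a compact $C\subset U$ with $\nu_x(C)\ge7/8$ for almost all $x\in N$.
\item If $A\subset U$ is compact and $\nu_x(A)\ge1/2$ for almost all $x\in N$, then $\overline{Gx_0}$ meets $A$.
\end{enumerate}
\end{lemma}

\begin{Pf}
Choose $q_0$ over $x_0$, and let $N$ be the projection of a small neighborhood of $q_0$. Part (1) follows from $(*)$.

For (2), choose a cutoff with $\theta$ very close to $1$ near $q_0$. Let $f\in C_c^\infty(\QQ)$ be nonnegative, equal to $1$ on $\pr^{-1}(A)\cap\supp\chi$, and supported over a prescribed neighborhood of $A$. By (\ref{R}) and lemma \ref{spec}(2), we have $Rf\ge1/4$ almost everywhere near $q_0$. By continuity, $Rf(q_0)\ge1/4$. So $\KK^kf(q_0)>0$ for some $k$, and $Gx_0$ meets the prescribed neighborhood.
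\end{Pf}

\section{Smoothness of the invariant complement}

We return to the conventions of the introduction. Let $U\subset\Omega$ and $\sigma$ be given by theorem \ref{reg}. Together with Haar measure along the orbits, $\sigma$ defines a smooth invariant measure $m_U$.

By lemma \ref{meas}, the orbits have a measurable invariant complement $E$ on $U$. Projection along $E$ is a measurable $\lieg$-valued $1$-form $\alpha$, defined on an invariant conull set, with
$$g^*\alpha=\Ad g\circ\alpha .$$

\begin{proposition}\label{compl}
The form $\alpha$ agrees almost everywhere with a smooth form on $U$.
\end{proposition}

\begin{Pf}
Let $U'$ be the set of points near which this holds. It is open and invariant. Fix $x_0\in U$, and take $N$ and $C$ from lemma \ref{every}. We must show that $x_0\in U'$.

Measure $\|\alpha\|$ with a Riemannian metric on $M$. The function $\log\|\alpha\|$ changes by a bounded amount under $S$. So by lemma \ref{tail} there is $s>0$ such that $\|\alpha\|^s\in L^1(\nu_x)$ for almost all $x$.

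Fix $T\ge8\dim G$ with $(T-1)^s\ge8$. By Furstenberg's theorem, $\frac1k\log|\Ad g\,v|$ converges in $p^{*k}$-probability to a positive constant, uniformly over unit vectors $v\in\lieg$ \cite[Chapter III]{BL}. So we can fix $k$ such that $\lambda^{2k}\le1/32$ and
$$p^{*k}\{g:|\Ad g\,v|\ge2T|v|\}\ge3/4\qquad\text{for all }v\in\lieg .$$

\emph{Step 1: a set that returns to itself.} We use the usual pruning argument for expanders. Let $U_1$ be the union of the components with $\nu_x(C)\ge7/8$. Inside $U_1$, define
$$B_0=U_1\setminus C,\qquad B_{n+1}=B_0\cup\{P^k1_{B_n}>1/2\}.$$
If $\nu_x(B_n)\le1/4$, then the spectral gap gives
$$\nu_x\{P^k1_{B_n}>1/2\}\le16\lambda^{2k}\nu_x(B_n)\le1/8.$$
So $\nu_x(B_n)\le1/4$ for all $n$. The set $\GG=U_1\setminus\bigcup B_n$ is contained in $C$, and has measure at least $3/4$ in each component of $U_1$. Moreover $P^k1_\GG\ge1/2$ on $\GG$. Hence, for all $x\in\GG$ and $v\in\lieg$,
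\begin{equation}\label{ret}
p^{*k}\{g:\ gx\in\GG,\ |\Ad g\,v|\ge2T|v|\}\ge1/4 .
\end{equation}

\emph{Step 2: an equation on transverse discs.} Choose a smooth complement to the orbits on $U$, not necessarily invariant. For $x\in C$ and $\xi\in Q_x$ with $|\xi|<r$, let $\tau_x(\xi)$ be the endpoint of the horizontal lift of the transverse $\sigma$-geodesic with initial vector $\xi$.

The group $G$ acts by transverse isometries. So if $r$ is small, then for $g\in S^k$ and $x,gx\in C$,
$$\tau_{gx}(g\xi)=\gamma(\xi)\,\tau_x(\xi).$$
Here $\gamma(\xi)\in G$ is as close to $g$ as we wish, and its derivatives of each order are bounded uniformly in $g$ and $x$.

Put $b_x=\tau_x^*\alpha$. This is a $\lieg$-valued $1$-form, defined almost everywhere on the $r$-ball of $Q_x$. It satisfies
\begin{equation}\label{eq}
g^*b_{gx}=\Ad\gamma\circ b_x+d\gamma\,\gamma^{-1},
\end{equation}
where $g:Q_x\to Q_{gx}$ is a linear isometry. Let $D$ be a bound for $|d\gamma\,\gamma^{-1}|$.

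\emph{Step 3: $b_x$ is bounded.} Let $U_2\subset U$ be an invariant set with $\int_{U_2}\|\alpha\|^s\,dm_U<\infty$. Countably many such sets exhaust $U$ up to a null set. On the bundle of $r$-balls in $Q$, define
$$\phi(x,\xi)=|b_x(\xi)|^s\quad\text{if }x\in\GG,\ \tau_x(\xi)\in U_2\text{ and }|b_x(\xi)|>D,$$
and $\phi=0$ otherwise. Then $\phi$ is integrable for the invariant measure $dm_U\,d\xi$.

Suppose $\phi(x,\xi)\neq0$. Apply (\ref{ret}) to a value $v$ of $b_x(\xi)$ that realizes its norm. By (\ref{eq}), with probability at least $1/4$ we have $gx\in\GG$ and
$$|b_{gx}(g\xi)|\ge T|b_x(\xi)|-D\ge(T-1)|b_x(\xi)|.$$
Thus $P^k\phi\ge2\phi$. Since $P$ preserves integrals, $\phi=0$ almost everywhere.

After discarding a null subset of $\GG$, we may assume that $\|b_x\|_\infty\le D$ for every $x\in\GG$, and that (\ref{ret}) still holds.

\emph{Step 4: $b_x$ is smooth.} Fix $x\in\GG$. Consider the linear forms $\ell\circ\Ad g$ on $\lieg$, where $|\ell|\le1$, $g\in S^k$ and $gx\in\GG$. By (\ref{ret}), their convex hull contains the ball of radius $T$. So there are finitely many such $g_i$, and endomorphisms $W_i$ of $\lieg$, with
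$$\sum W_i\Ad g_i=I,\qquad\sum\|W_i\|\le\dim G/T\le1/8 .$$
Let $\gamma_i$ correspond to $g_i$ as in step 2. If $r$ was chosen small enough, then $J=\sum W_i\Ad\gamma_i$ is invertible, with $\|J^{-1}\|\le2$.

Combining the equations (\ref{eq}), we get $b=\mathcal Tb+c$, where
$$(\mathcal Tb)_x=\sum_iJ^{-1}W_i\,g_i^*b_{g_ix},$$
and the forms $c_x$ are bounded in every $C^j$ norm, uniformly in $x$. Take all norms to be suprema over $x\in\GG$. Since the $g_i$ act as linear isometries,
$$\|\nabla^j\mathcal Tb\|_\infty\le\tfrac12\|\nabla^jb\|_\infty+C_j\|b\|_{C^{j-1}},$$
where the last term is absent for $j=0$. So $\sum\mathcal T^nc$ converges in every $C^j$. By step 3, $\mathcal T^nb\to0$ in $L^\infty$, so the sum of this series is $b$.

By equivariance, $\alpha$ is smooth on a ball of uniform radius about each point of $\GG$. Hence $\overline\GG\subset U'$. By lemma \ref{every}(2), $\overline{Gx_0}$ meets $\overline\GG$. Since $U'$ is open and invariant, $x_0\in U'$.
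\end{Pf}

\section{Proofs of the main results}

\subsection{The invariant geometry: proof of \ref{main}(1)}

By proposition \ref{compl}, $E$ is a smooth invariant distribution on $U$, and $\sigma$ is an invariant metric on it. Let $X\to U$ be its bundle of orthonormal frames. This bundle has an invariant probability measure equivalent to Lebesgue measure.

The tensor $(v,w)\mapsto\alpha([v,w])$ on $E$ defines an equivariant map from $X$ to a sum of copies of the adjoint representation. By the Borel density theorem it vanishes, so $E$ is integrable. The group $G$ permutes the leaves of $E$ isometrically.

If $\mathcal L$ is a small piece of a leaf, then $(g,y)\mapsto gy$ is a local diffeomorphism from $G\times\mathcal L$ to $U$. The orthogonal sum of the Killing form and $\sigma$ is invariant, and pulls back to the product metric. $\diamondsuit$

\subsection{Orbit closures: proof of \ref{main}(2) and (3)}

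The argument follows Cartan's proof of the closed subgroup theorem, as in Molino's theory \cite{Mol}. Completeness of $U$ is not available, and commutation with $G$ takes its place.

The Levi-Civita connection of the leaves of $E$ gives vector fields $Z_w$ on $X$, for $w\in\RR^d\oplus\mathfrak o(d)$. They commute with $G$, and together with $\lieg$ they form a framing of $X$. Let $\phi_w$ be the time-one map of $Z_w$. Its domain is an invariant open set.

Fix $x\in X$, and let $X_0$ be the closure of $Gx$ in $X$. Suppose $g_nx\to y$. We can write $g_nx=h_n\phi_{w_n}(y)$ with $w_n\to0$. Then $\phi_{-w_n}(x)$ belongs to $Gy$ and tends to $x$. This has two consequences:
\begin{itemize}
\item every orbit in $X_0$ is dense in $X_0$;
\item $X_0\subset G\cdot B$ for every neighborhood $B$ of $x$.
\end{itemize}
By the second, there is $r>0$ such that $\phi_w$ is defined on all of $X_0$ for $|w|<r$. The same $r$ works for all base points close to $x$. By the first, if $\phi_w(x)\in X_0$, then $\phi_w$ and $\phi_{-w}$ both preserve $X_0$.

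Let $\lieg'$ be the set of $w$ such that the local flow of $Z_w$ preserves $X_0$. It is a linear subspace, by the Trotter formula, and these flows are complete on $X_0$. If $\phi_{w_n}(x)\in X_0$ with $w_n\to0$ and $w_n\ne0$, then taking powers of $\phi_{w_n}$ shows that every limit of $w_n/|w_n|$ lies in $\lieg'$.

Let $\mathfrak c$ be a complement of $\lieg'$. It follows that in the local coordinates
$$(g,w',w'')\mapsto g\,\phi_{w'}\phi_{w''}(x),\qquad w'\in\lieg',\ w''\in\mathfrak c,$$
the set $X_0$ is given by $w''=0$. Any point of $X_0$ can play the role of $x$. So $X_0$ is a connected submanifold, framed by $\lieg\oplus\lieg'$.

The structure functions of the $Z_w$ are continuous and invariant, hence constant on $X_0$. So $\lieg'$ is a Lie algebra of complete vector fields on $X_0$, and it integrates to a Lie group action commuting with $G$.

Let $K$ be the stabilizer of $X_0$ in $\mathrm O(d)$. It normalizes $\lieg'$, and its Lie algebra lies in $\lieg'$. Let $G'$ be the Lie group generated by $\lieg'$ and $K$. Then
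$$X_0=(G\times G')/\Lambda,$$
with $\Lambda$ discrete. The projection of $\Lambda$ to $G'$ is dense, because $Gx$ is dense in $X_0$.

Distinct orbit closures in $X$ are disjoint, so two points of $X_0$ in the same fiber differ by an element of $K$. The projection of $X_0$ to $U$, which is an orbit closure, is therefore the submanifold $K\backslash(G\times G')/\Lambda$.

To see that $\Lambda$ is a lattice, choose a small $w$ such that the orbit closure of $\phi_w(x)$ carries an invariant probability measure. This is true for almost every $w$. The map $\phi_{-w}$ transports that measure to $X_0$.

Any $G$-invariant probability measure on $X_0$ lifts to $G\times G'$ as a product of Haar measure on $G$ with a Radon measure on $G'$. The second factor is right invariant under the dense projection of $\Lambda$, so it is a right Haar measure. Finiteness forces $G'$ to be unimodular. Thus $\Lambda$ is a lattice, and the invariant probability measure is unique. This proves (2).

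Let $\mu$ be ergodic with vanishing transverse exponents. By lemma \ref{meas} and theorem \ref{reg}(3), $\mu(U)=1$. Almost every orbit is dense in the support of $\mu$, so $\mu$ is carried by a single orbit closure in $U$. By uniqueness it is the Haar measure. This proves (3). $\diamondsuit$

\subsection{Deduction of corollaries \ref{embed}, \ref{low} and \ref{entropy}}

For corollary \ref{embed}, write the cocycle on $Q$ as $\rho\,c$, by theorem \ref{sr}. On the compact extension defined by $c$, the reduction gives a $\rho$-equivariant map to $\mathrm{GL}_d(\RR)/R$. By the Borel density theorem, $\rho(G)$ lies in a conjugate of $R$. If $\lieg$ does not embed in $\mathfrak r$, then $\rho$ is trivial, and theorem \ref{main}(3) applies.

The fixed set of $G$ lies in that of a maximal compact subgroup, which is a union of submanifolds of positive codimension. So absolutely continuous invariant measures are carried by $\Omega$. Corollary \ref{low} is now the case $R=\mathrm{GL}_d(\RR)$, applied to each ergodic component.

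For corollary \ref{entropy}, the exponents of $a$ along the orbits are those of $\Ad a$. By Pesin's entropy formula \cite{Pes}, $h_\mu(a)-h_0(a)$ is the integral of the sum of the positive transverse exponents. By lemma \ref{meas} and theorem \ref{main}, it vanishes if and only if $\mu(U)=1$. If $\mu$ is moreover ergodic, the standard submanifold carrying it has positive Lebesgue measure, and so is open. $\diamondsuit$

\subsection{Global stability: proof of \ref{global}}

Let $U_c$ be the set of points of $U$ whose orbit has compact closure in $U$. If $X_0\subset X$ is a compact orbit closure, then for small $r$ the tube
$$\{\phi_w(z):z\in X_0,\ |w|\le r\}$$
is a compact invariant neighborhood of $X_0$. So $U_c$ is open. As $M$ is connected, it suffices to show that $U_c$ is closed.

Fix a smooth metric $\sigma_0$ on $Q$ over the compact manifold $M$. Let $\nu$ be the Haar measure of a compact orbit closure in $U$. The $\nu$-measurable invariant metrics at finite $L^2$ distance from $\sigma_0$ form a nonempty closed convex subset of a complete CAT(0) space. Let $\sigma_\nu$ be its point closest to $\sigma_0$, and put $v=\exp_{\sigma_\nu}^{-1}\sigma_0$.

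The section $v$ belongs to a unitary representation of $G$. By minimality of $\sigma_\nu$, it is orthogonal to the invariant vectors. Since $\exp^{-1}$ is $1$-Lipschitz in nonpositive curvature,
$$\|gv-v\|_2\le\sup_M\operatorname{dist}(g\sigma_0,\sigma_0).$$
The spectral gap therefore bounds $\|v\|_2$ independently of $\nu$. Thus the invariant probability measures $(\sigma_\nu)_*\nu$ on $\QQ$ form a tight family.

Let $x_n\in U_c$ converge to $x\in M$, and let $\nu_n$ be the Haar measure of $\overline{Gx_n}$. A subsequence of the lifted measures converges to an invariant probability measure on $\QQ$. By lemma \ref{exh}(3), the limit is carried by $O$. Hence, along a subsequence, there are frames $y_n$ over points of $\overline{Gx_n}$ that converge to some $y\in X$.

For large $n$, we have $\overline{Gy}=\phi_{-w_n}(\overline{Gy_n})$ with $w_n$ small. So $\overline{Gy}$ is compact. A compact invariant tube around it contains $\overline{Gy_n}$ for all large $n$. The projection of this tube is a compact invariant subset of $U$ containing $x_n$ for large $n$, and hence containing $x$. Therefore $x\in U_c$. $\diamondsuit$

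\begin{thebibliography}{DSVX}
\bibitem[AS]{AS} C. Arosemena Serrato, \emph{Classification of higher rank codimension one actions}, arXiv:2611.36972.
\bibitem[BFM]{BFM} U. Bader, C. Frances, K. Melnick, \emph{An embedding theorem for automorphism groups of Cartan geometries}, Geom. Funct. Anal. 19 (2009); arXiv:0709.3844.
\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe, A. Valette, \emph{Kazhdan's property (T)}, Cambridge Univ. Press, 2008.
\bibitem[BL]{BL} P. Bougerol, J. Lacroix, \emph{Products of random matrices with applications to Schr\"odinger operators}, Birkh\"auser, 1985.
\bibitem[BFH]{BFH} A. Brown, D. Fisher, S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T)}, Ann. of Math. 196 (2022).
\bibitem[DSVX]{DSVX} D. Damjanovi\'c, R. Spatzier, K. Vinhage, D. Xu, \emph{The Zimmer program for partially hyperbolic actions}, arXiv:2211.08195.
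\bibitem[FH]{FH} D. Fisher, T. Hitchman, \emph{Cocycle superrigidity and harmonic maps with infinite-dimensional targets}, Int. Math. Res. Not. (2006).
\bibitem[FM1]{FM03} D. Fisher, G. Margulis, \emph{Local rigidity for cocycles}, Surveys in Differential Geometry VIII (2003).
\bibitem[FM2]{FM05} D. Fisher, G. Margulis, \emph{Almost isometric actions, property (T), and local rigidity}, Invent. Math. 162 (2005).
\bibitem[KL]{KL} A. Katok, J. Lewis, \emph{Global rigidity results for lattice actions on tori and new examples of volume-preserving actions}, Israel J. Math. 93 (1996).
\bibitem[La]{Lab} F. Labourie, \emph{Large groups actions on manifolds}, Proc. ICM, Berlin, 1998.
\bibitem[Mo]{Mol} P. Molino, \emph{Riemannian foliations}, Birkh\"auser, 1988.
\bibitem[Pe]{Pes} Ya. Pesin, \emph{Characteristic Lyapunov exponents and smooth ergodic theory}, Russian Math. Surveys 32 (1977).
\bibitem[RW]{RW} F. Rodriguez Hertz, Z. Wang, \emph{Real-analytic actions of higher-rank lattices preserving an ergodic volume}, arXiv:2611.27557.
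\bibitem[T]{T} \emph{Groups with Property (T) and the Zimmer program}, preprint, arXiv:2612.17293.
\bibitem[Z1]{Z86} R. Zimmer, \emph{Actions of semisimple groups and discrete subgroups}, Proc. ICM, Berkeley, 1986.
\bibitem[Z2]{Z88} R. Zimmer, \emph{Arithmeticity of holonomy groups of Lie foliations}, J. Amer. Math. Soc. 1 (1988).
\bibitem[Z3]{Z91} R. Zimmer, \emph{Spectrum, entropy, and geometric data for smooth actions of Kazhdan groups}, Israel J. Math. 75 (1991).
\end{thebibliography}

\end{document}
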